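\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\pH}{{}^p\!\mathcal H}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{im}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\title[The Decomposition Theorem by Witten deformation]{The Decomposition Theorem for semisimple local systems by Witten deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

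\begin{document}

\begin{abstract}
We give a short proof of Sabbah's Decomposition Theorem for a semisimple local system on a smooth projective variety and a proper holomorphic map defined on an open subset. We test perverse sheaves on their Morse groups, and obtain the Hard Lefschetz and Hodge--Riemann properties of these groups from the K\"ahler identities for an exponentially weighted harmonic metric.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cF$ be a semisimple complex local system of finite rank on a smooth complex projective variety $X$ of dimension $n$. By work of Corlette \cite{Cor} and Simpson \cite{Sim92}, it carries a harmonic metric. The K\"ahler identities then hold for forms with values in $\cF$, and the Hard Lefschetz Theorem for $H^*(X,\cF)$ follows at once. The relative form of this result is due to Sabbah \cite[Main Theorem 1]{Sab}, who built the theory of polarizable twistor $\mathcal D$-modules to prove it.

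We show that the relative form can also be read off from the K\"ahler identities, once the metric has been multiplied by an exponential weight. The proof is completed in \S\S\ref{sec:dec} and \ref{sec:ss}.

\begin{mainthm}[Sabbah]
Let $U\subset X$ be open in the classical topology, $f:U\to Y$ a proper holomorphic map to a complex manifold, and $\eta$ the first Chern class of an ample line bundle on $X$. Put $K=Rf_*(\cF_{|U})[n]$ and $P^j=\pH^j(K)$. Then:
\begin{enumerate}
\item $\eta^k:P^{-k}\to P^k$ is an isomorphism for every $k\geq0$;
\item $K\simeq\bigoplus_jP^j[-j]$;
\item each $P^j$ is a locally finite direct sum of intersection complexes $\IC(\cL)$, where $\cL$ is a local system on a smooth dense Zariski open subset of an irreducible closed analytic subset of $Y$;
\item if $U=X$ and $Y$ is projective, these local systems $\cL$ are semisimple.
\end{enumerate}
\end{mainthm}

\begin{remarks}\leavevmode
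\begin{enumerate}
\item For constant coefficients the theorem goes back to \cite{BBD} and \cite{Sai88}. For algebraic maps it extends to all semisimple perverse sheaves, by the analytic work of Mochizuki \cite{Moc07} or the arithmetic work of \cite{Dri,BK,Gai}. When $f$ is only holomorphic, the earlier proofs known to us all use twistor $\mathcal D$-modules.

\item We prove (1)--(3) for any harmonic bundle on any K\"ahler manifold $U$ (Theorem~\ref{th:kahler}). This too is known, by Saito \cite{Sai90} for constant coefficients and by Mochizuki \cite{Moc22} in general. What is new here is the proof.

\item Besides the existence of harmonic metrics, classical Hodge theory and the formalism of perverse sheaves, we quote four things: resolution of singularities, the essential self-adjointness of Dirac operators on complete manifolds, the exactness of Morse groups in stratified Morse theory, and Deligne's implication $(1)\Rightarrow(2)$. We use no $\mathcal D$-modules, no weight filtrations and no asymptotics of singular metrics.

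\item The other results of \cite{Sab}, on twistor $\mathcal D$-modules and on graded nearby and vanishing cycles, are neither used nor reproved.
\end{enumerate}
\end{remarks}

Here is how the proof goes. Near a point $y\in Y$ choose a general linear form $\ell$ and put $\varphi=\re\ell\circ f$. The Morse group of $K$ at $y$ is a relative cohomology group $V$ of sublevel sets of $\varphi$, and (1) amounts to the Hard Lefschetz Theorem for $V$. As $\varphi$ is pluriharmonic, a harmonic metric $h$ gives a family of harmonic metrics $e^{-2t\varphi}h$. We do not try to represent $V$ by harmonic forms, since that would need control at the boundary. We only project compactly supported representatives onto the part of the spectrum of the Laplacian below $e^{-10t}$. This projection commutes with the Lefschetz operator, and it preserves the Poincar\'e pairing up to an exponentially small error. So the linear algebra of forms at a point passes to $V$. This gives (1), and also the Hodge--Riemann relation needed for (3). Each stratum of $Y$ is treated independently of the others.

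Several ideas are borrowed.
\begin{enumerate}
\item The deformation is Witten's \cite{Wit}. That it preserves harmonic bundles is noted in \cite[\S8.1]{Sab}, for use with the Fourier--Laplace transform. Its K\"ahler identities underlie the Hodge theory of Landau--Ginzburg models \cite{Fan,LW}, which is developed under growth conditions at infinity. The link between exponentially small eigenvalues and sublevel sets of non-Morse functions is studied in \cite{LNV}.
\item The deduction of (3) from a nondegenerate intersection form, and of the latter from Hodge--Riemann relations, is the strategy of de Cataldo and Migliorini \cite{dCM}. The Weil operator for semisimple local systems is taken from Wei and Yang \cite{WY}.
\item In \S\ref{sec:cur} we apply the formality argument of \cite{DGMS} and \cite[\S2]{Sim92}, and in \S\ref{sec:ss} the determinant argument of Deligne \cite[\S4.2]{Del71}.
\end{enumerate}

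How does this compare with the shorter proofs known for algebraic maps? Wei and Yang \cite{WY} adapt the induction of \cite{dCM}, which proves the theorem together with Lefschetz and Hodge--Riemann theorems for the perverse filtration. They rely on mixed twistor structures and on Simpson's semisimplicity theorem for smooth families \cite{Sim93}. We need neither the induction nor these two inputs. Recently Wen \cite{Wen} gave a short proof for coefficients of geometric origin. He also tests perverse sheaves on an exact functor. His functor is global: it is built from cyclic covers, is shown to be fully faithful, and reduces the theorem to Deligne's results on smooth families. Both arguments use an ample line bundle on the target, which a holomorphic map to a complex manifold does not provide.

After the preliminaries, \S\ref{sec:cur} finds good representatives for classes supported on a fibre. The analysis is in \S\ref{sec:wit}, and it is related to Morse groups in \S\ref{sec:morse}. Parts (1)--(3) are proved in \S\ref{sec:dec} and part (4) in \S\ref{sec:ss}.

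\setcounter{section}{-1}
\section{Preliminaries}

Manifolds have pure dimension but need not be connected. A current is a form with distribution coefficients.

\subsection{Harmonic bundles}\label{subsec:harm}
We refer to \cite[\S\S1--2]{Sim92}. Let $\cF$ be a local system on a complex manifold $M$, let $(H,D)$ be the associated flat $C^\infty$ bundle and $(H^\vee,D^\vee)$ its dual. A Hermitian metric $h$ on $H$ determines a decomposition $D=\nabla+\Theta$, with $\nabla$ unitary and $\Theta$ self-adjoint. Put
\[
D'=\nabla^{1,0}+\Theta^{0,1},\qquad D''=\nabla^{0,1}+\Theta^{1,0},\qquad D^c=i(D''-D').
\]
The metric is \emph{harmonic} if $(D'')^2=0$. We then also call $\cF$ harmonic. This property is stable under duals, tensor products and holomorphic pull-backs. \emph{Every semisimple local system on a compact K\"ahler manifold has a harmonic metric} (\cite{Cor}, \cite[Theorem~1]{Sim92}).

Replacing $h$ by $e^{-2t\varphi}h$, for a real function $\varphi$, adds $t(\partial\varphi-\bar\partial\varphi)$ to $D''$ and $t\,\bar\partial\partial\varphi$ to $(D'')^2$. Hence \emph{$e^{-2t\varphi}h$ is harmonic if $h$ is harmonic and $\varphi$ is pluriharmonic}.

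The \emph{Weil operator} is the antilinear map from $H$-valued to $H^\vee$-valued forms, or currents, given by
\[
\sigma(a\otimes e)=i^{q-p}\,\bar a\otimes h(\,\cdot\,,e)\qquad(a\text{ of type }(p,q)).
\]
The metric identifies $D^\vee$ with $\nabla-\Theta$, so a comparison of types gives $D^\vee\sigma=\sigma D^c$. Holomorphic pull-back of forms commutes with $\sigma$, $D$ and $D^c$. By transposition, proper holomorphic push-forward of currents commutes with $D$ and $D^c$.

Suppose that $h$ is harmonic and that $\omega$ is a K\"ahler form. Put $L=\omega\wedge{}$ and $\Delta=DD^*+D^*D$. The K\"ahler identities are local, and they give:
\begin{itemize}
\item $\Delta$ commutes with $L$;
\item $D^c$ anticommutes with $D$ and with $D^*$;
\item $\Delta$ is also the Laplacian of $D^c$, so that $\sigma$ intertwines the Laplacians of $H$ and $H^\vee$.
\end{itemize}

\subsection{Linear algebra}

\begin{lemma}\label{lem:pointwise}
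There is a constant $C$, depending only on $n$, such that every $L^2$ form $x$ of degree $n-k$ $(k\geq0)$, with values in a Hermitian bundle on a K\"ahler manifold of dimension $n$, satisfies
\[
\|x\|\leq C\|L^kx\|,\qquad
\|x\|^2\leq C\Bigl|\int L^kx\wedge\sigma x\Bigr|+C\|L^{k+1}x\|^2.
\]
\end{lemma}

\begin{proof}
The first inequality holds at each point, because $L^k$ is bijective in degree $n-k$. For the second, write $x=x_0+x_1$ with $L^{k+1}x_0=0$ and $x_1$ orthogonal to $\ker L^{k+1}$ at each point. Then $\|x_1\|\leq C\|L^{k+1}x\|$. Weil's formula for the Hodge star of a primitive form \cite[Proposition 6.29]{Voi} gives $\int L^kx_0\wedge\sigma x_0=\pm k!\,\|x_0\|^2$. Hence $\|x\|^2\leq|\int L^kx\wedge\sigma x|+C\|x\|\,\|x_1\|$, which implies the claim.
\end{proof}

\begin{lemma}\label{lem:orth}
Let $A$ and $\check A$ be finite-dimensional graded vector spaces with operators $\eta$ of degree $2$, adjoint to each other for a pairing $A^j\times\check A^{-j}\to\CC$. Assume that, for every $k\geq0$,
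\begin{enumerate}
\item $\eta^k:A^{-k}\to A^k$ is bijective;
\item if $0\neq a\in A^{-k}$ and $\eta^{k+1}a=0$, then $\eta^ka$ is not orthogonal to $\check A$.
\end{enumerate}
Then no nonzero element of $A$ is orthogonal to $\check A$.
\end{lemma}

\begin{proof}
The orthogonal of $\check A$ is graded and stable under $\eta$. If it is nonzero, it contains a homogeneous $b\neq0$ with $\eta b=0$. By (1), $b$ has degree $k\geq0$ and $b=\eta^ka$ with $a\in A^{-k}$. This contradicts (2).
\end{proof}

\subsection{Stratifications}\label{subsec:strat}
Let $f:U\to Y$ be a proper holomorphic map of complex manifolds. There is a complex analytic Whitney stratification $\cS$ of $Y$, with connected strata, which is \emph{adapted} to $f$ \cite[I.1.7]{GM}. This means that $U$ has a Whitney stratification in which each $f^{-1}(S)$, $S\in\cS$, is a union of strata mapped submersively to $S$. Direct images of local systems then lie in the category $D^b_\cS(Y)$ of $\cS$-constructible complexes, to which the perverse $t$-structure restricts. Moreover
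\begin{equation}\label{eq:subm}
df(T_xU)\supset T_{f(x)}S\qquad\text{whenever }f(x)\in S.
\end{equation}

Let $S$ be a stratum of dimension $d$, with inclusion $i_S$, and let $y\in S$. A \emph{normal slice} is a small complex submanifold $Y_1$ of codimension $d$ that is transverse to all strata and meets $S$ only at $y$. By \eqref{eq:subm}, $U_1=f^{-1}(Y_1)$ is a submanifold of codimension $d$. The induced stratification of $Y_1$ is adapted to $U_1\to Y_1$ and has $\{y\}$ as a stratum. Because Whitney stratifications are locally trivial along strata, the functor $G\mapsto G_{|Y_1}[-d]$ is $t$-exact on $D^b_\cS(Y)$, and it takes the morphism $i_S^!G\to i_S^*G$ to the corresponding morphism at $y$ (see \cite[\S3.5]{dCM}). By base change it takes $Rf_*\cF[\dim U]$ to $Rf_*(\cF_{|U_1})[\dim U_1]$, compatibly with cup products.

\section{Currents supported on a compact analytic set}\label{sec:cur}

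Let $\cF$ be a harmonic local system on a K\"ahler manifold $M$ of dimension $n$, and let $Z\subset M$ be a compact analytic subset. Recall that $H^j_Z(M,\cF)$ is dual to $H^{2n-j}(Z,\cF^\vee)$. A closed current supported on $Z$ defines a class in it, by evaluation on closed forms defined near $Z$.

\begin{proposition}\label{prop:cur}
Every class in $H^j_Z(M,\cF)$ is represented by a current $T$ such that $DT=D^cT=0$, and $\psi T=0$ for every smooth function $\psi$ vanishing on $Z$.
\end{proposition}

\begin{proof}
On a compact K\"ahler manifold, the inclusion of $(\ker D^c,D)$ in the complex of all currents is a quasi-isomorphism. Indeed, the quotient is isomorphic to $(\im D^c,-D)$. If $G$ is the Green operator, then $\im D^c$ is stable under $D^*G$ and is killed by the harmonic projection. So $D(D^*G)+(D^*G)D$ is the identity on $\im D^c$, and the quotient is acyclic.

Assume first that $Z$ is a finite union of compact complex submanifolds $Z_a$ whose intersections $Z_I=\bigcap_{a\in I}Z_a$ are all submanifolds. The Mayer--Vietoris double complex of smooth forms on the $Z_I$ computes $H^*(Z,\cF^\vee)$. Dually, $H^*_Z(M,\cF)$ is computed by the double complex of currents on the $Z_I$, whose differentials are $D$ and the alternating sum of push-forwards. The class of a cycle $(T_I)_I$ is that of the sum $T$ of the push-forwards to $M$ of the currents $T_a$. By the first paragraph, the currents killed by $D^c$ form a quasi-isomorphic double subcomplex. So we may assume $D^cT_I=0$ for all $I$, and then $T$ has the required properties.

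In general, there is a finite sequence $\pi:M'\to M$ of blow-ups with compact smooth centres such that $Z'=\pi^{-1}(Z)$ is a simple normal crossing divisor, apart from the components of $M$ contained in $Z$ \cite[Theorem 1.10]{BM}. The manifold $M'$ is K\"ahler \cite[Proposition 3.24]{Voi}. Since $\pi_*\pi^*$ is the identity, $\pi_*:H^j_{Z'}(M',\pi^*\cF)\to H^j_Z(M,\cF)$ is onto. We push forward the currents found on $M'$.
\end{proof}

\section{Hodge theory with an exponential weight}\label{sec:wit}

\subsection{The setting}
Let $(M,\omega)$ be a \emph{complete} K\"ahler manifold of dimension $n$, let $\cF$ be a local system with harmonic metric $h$, and let $\varphi:M\to\RR$ be pluriharmonic. For $W\subset M$ open, let $\cC_c(W,H)$ be the complex of $H$-valued currents with compact support in $W$. Put
\begin{align*}
V^j&=H^{n+j}_c(\{-1<\varphi\leq9\},\cF)
 =H^{n+j}\bigl(\cC_c(\{\varphi>-1\},H)\big/\cC_c(\{\varphi>9\},H)\bigr),\\
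\check V^j&=H^{n+j}_c(\{-9\leq\varphi<1\},\cF^\vee)
 =H^{n+j}\bigl(\cC_c(\{\varphi<1\},H^\vee)\big/\cC_c(\{\varphi<-9\},H^\vee)\bigr).
\end{align*}
(The only role of the number $9$ is to be large compared with $1$.) Thus a class $[u]\in V$ is represented by a current $u$ with compact support in $\{\varphi>-1\}$ such that $Du$ is supported in $\{\varphi>9\}$. Replacing $(\cF,\varphi)$ by $(\cF^\vee,-\varphi)$ exchanges $V$ and $\check V$, so whatever we prove for one holds for the other.

Smooth forms compute the same groups. On smooth representatives, Stokes' formula shows that
\[
\langle[u],[v]\rangle=\int_Mu\wedge v
\]
is a well-defined pairing $V^j\times\check V^{-j}\to\CC$. The operator $L$ induces cup product with $\eta=[\omega]$ on $V$ and on $\check V$, and these two operators are adjoint.

\begin{theorem}\label{th:wit}
Assume that $V$ and $\check V$ are finite-dimensional and that the pairing is perfect. Let $k\geq0$.
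\begin{enumerate}
\item The map $\eta^k:V^{-k}\to V^k$ is bijective.
\item Let $T$ be a compactly supported current of degree $n-k$ with $DT=D^cT=0$ and $\varphi T=0$. If $[T]\neq0$ and $\eta^{k+1}[T]=0$ in $V$, then $\langle\eta^k[T],[\sigma T]\rangle\neq0$.
\end{enumerate}
\end{theorem}

In (2), both $T$ and $\sigma T$ are closed and supported in $\{\varphi=0\}$, so their classes are defined.

\subsection{Projection to the bottom of the spectrum}
For $t\geq1$, give $H$ the harmonic metric $e^{-2t\varphi}h$ and $H^\vee$ the dual metric. We write $(\ ,\ )_t$ and $\|\ \|_t$ for the $L^2$ products and norms, so that $|\int u\wedge v|\leq\|u\|_t\|v\|_t$. The Weil operator is now $\sigma_t=e^{-2t\varphi}\sigma$. All estimates below are for $t\to\infty$, with the currents fixed.

Put $Q_t=D+D^*_t$ and $\Delta_t=Q_t^2$. On a complete manifold, a symmetric first order operator with bounded symbol is essentially self-adjoint on smooth compactly supported sections, and so are its powers \cite{Che}. No condition on the terms of order zero is needed. This applies to $Q_t$, and we may define
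\[
\Pi_t=\text{the spectral projector of $\Delta_t$ for the interval }[0,e^{-10t}],\qquad E_t=\im\Pi_t.
\]
We use the same notation for $H^\vee$.

Bounded functions of $\Delta_t$ commute with $Q_t$ and preserve degrees, so they commute with $D$ and $D_t^*$ on the domain of $Q_t$. In particular $D$ and $D^*_t$ preserve $E_t$ and have norm at most $e^{-5t}$ on it. By \S\ref{subsec:harm} and essential self-adjointness, $\Pi_t$ commutes with the bounded operator $L$, hence with its adjoint, and with the isometry $\sigma_t$. It also commutes with the Hodge star from $H$-valued to $H^\vee$-valued forms, so that
\begin{equation}\label{eq:transp}
\int\Pi_tu\wedge\Pi_tv=\int\Pi_tu\wedge v
\end{equation}
for $L^2$ forms $u$ and $v$.

\begin{lemma}\label{lem:size}
The elements of $E_t$ are smooth. For every compactly supported current $u$ there is a unique $\Pi_tu\in E_t$ with $(\Pi_tu,x)_t=(u,x)_t$ for all $x\in E_t$. If $u$ is supported in $\{\varphi>c\}$, then
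\[
\|\Pi_tu\|_t=O(e^{-ct}),\qquad\|\Pi_tDu\|_t=O(e^{-(c+5)t}).
\]
\end{lemma}

\begin{proof}
The map $x\mapsto\tilde x=e^{-t\varphi}x$ is an isometry from $\|\ \|_t$ to $\|\ \|_0$. It turns $Q_t$ into $Q_0+tR$, where $R$ is the sum of $d\varphi\wedge{}$ and its adjoint, an operator of order zero. For $M_1\Subset M_2\Subset M$, the interior estimate for the elliptic operator $Q_0$ gives, in Sobolev norms,
\[
\|\tilde x\|_{W^{s+1}(M_1)}\leq Ct\,\bigl(\|\widetilde{Q_tx}\|_{W^s(M_2)}+\|\tilde x\|_{W^s(M_2)}\bigr)
\]
with $C$ independent of $t$. Now $Q_t$ preserves $E_t$ and has norm at most $1$ there. By induction on $s$, every $x\in E_t$ is smooth and satisfies $\|\tilde x\|_{W^s(M_1)}\leq C_{s,M_1}t^s\|x\|_t$.

The current $u$ has finite order, and its support lies in $\{\varphi>c+\delta\}$ for some $\delta>0$. Therefore, for some $m$ and all $x\in E_t$,
\[
|(u,x)_t|=|(u,e^{-t\varphi}\tilde x)_0|\leq Ct^me^{-(c+\delta)t}\|x\|_t.
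\]
This gives the existence of $\Pi_tu$ and the first bound. The second follows from $(Du,x)_t=(\Pi_tu,D_t^*x)_t$.
\end{proof}

By duality, $\Pi_t$ still commutes with $L$ and $\sigma_t$ on compactly supported currents.

\begin{lemma}\label{lem:key}
Let the currents $u$ and $v$ represent classes in $V^j$ and $\check V^{-j}$.
\begin{enumerate}
\item We have $\|\Pi_tu\|_t=O(e^t)$. If $[u]=0$, then $\|\Pi_tu\|_t=O(e^{-4t})$. The same holds for $v$.
\item We have $\int\Pi_tu\wedge\Pi_tv=\langle[u],[v]\rangle+O(e^{-3t})$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $[u]=0$, then $u=Dw+w'$, where $w$ and $w'$ have compact support in $\{\varphi>-1\}$ and $\{\varphi>9\}$ respectively. So (1) follows from Lemma \ref{lem:size}.

By (1), a change of representatives changes the integral in (2) by $O(e^{-3t})$. We may thus take $u$ and $v$ smooth. Their supports show that
\[
\|u\|_t,\ \|v\|_t=O(e^t),\qquad\|Du\|_t,\ \|D^\vee v\|_t=O(e^{-9t}).
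\]
Let $G_t$ be the bounded operator equal to $0$ on $E_t$ and to $\Delta_t^{-1}$ on $E_t^\perp$. Then
\[
u-\Pi_tu=D(D_t^*G_tu)+D_t^*G_t(Du),\qquad\|D_t^*G_t\|\leq\|Q_tG_t\|\leq e^{5t}.
\]
Multiply by $v$, and integrate the first term by parts. We obtain
\[
\Bigl|\int(u-\Pi_tu)\wedge v\Bigr|\leq e^{5t}\bigl(\|u\|_t\|D^\vee v\|_t+\|Du\|_t\|v\|_t\bigr)=O(e^{-3t}),
\]
and we conclude by \eqref{eq:transp}.
\end{proof}

\subsection{Proof of Theorem \ref{th:wit}}
As the pairing is perfect, Lemma \ref{lem:key} shows that
\begin{equation}\label{eq:detect}
\|\Pi_tu\|_t=o(e^{-t})\ \Longrightarrow\ [u]=0.
\end{equation}

(1) Let $[u]\in V^{-k}$ with $\eta^k[u]=0$. By Lemma \ref{lem:key}(1), $L^k\Pi_tu=\Pi_tL^ku$ has norm $O(e^{-4t})$. By Lemma \ref{lem:pointwise}, so has $\Pi_tu$. Hence $[u]=0$, and $\eta^k$ is injective on $V^{-k}$. Its transpose $\eta^k:\check V^{-k}\to\check V^k$ is injective for the same reason.

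(2) Put $x_t=\Pi_tT$. As in (1), $\|L^{k+1}x_t\|_t=O(e^{-4t})$. From $\varphi T=0$ we get $e^{-2t\varphi}T=T$. So $\sigma T=\sigma_tT$ and $\Pi_t\sigma T=\sigma_tx_t$. If $\langle\eta^k[T],[\sigma T]\rangle$ were zero, Lemma \ref{lem:key}(2) would give $\int L^kx_t\wedge\sigma_tx_t=O(e^{-3t})$. Then $\|x_t\|_t=O(e^{-3t/2})$ by Lemma \ref{lem:pointwise}, and $[T]=0$ by \eqref{eq:detect}.\qed

\section{Morse groups}\label{sec:morse}

Let $f:U\to Y$ be a proper holomorphic map of complex manifolds, with $\dim U=n$. Let $\cF$ be a local system on $U$, and put $K=Rf_*\cF[n]$ and $P^j=\pH^j(K)$. Let $\cS$ be an adapted stratification having a point $y$ as a stratum, and put $Z=f^{-1}(y)$.

\subsection{Review of stratified Morse theory}
Choose coordinates $z$ centred at $y$. A general linear form $\ell(z)$ does not vanish identically on any limit at $y$ of tangent spaces to the other strata. Fix such a form. If the ball $B=\{|z|<r\}$ is small enough, and $\varepsilon>0$ is then small enough, the following hold.
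\begin{enumerate}
\item[(a)] The sphere $\partial B$ is transverse to the strata, and the restriction of $\re\ell$ to each stratum has no critical point in $\overline B\setminus\{y\}$.
\item[(b)] The restriction of $\re\ell$ to each $S\cap\partial B$, $S\in\cS$, has no critical point with $|\re\ell|\leq\varepsilon$.
\item[(c)] The functor
\[
\Phi(G)=R\Gamma_c\bigl(\overline B\cap\{-\varepsilon<\re\ell\leq\varepsilon\},\,G\bigr)
\]
is $t$-exact on $D^b_\cS(Y)$: it sends perverse sheaves to vector spaces in degree $0$.
\end{enumerate}
See \cite[Part I, Chapter 3, and II.6.A]{GM}. The complex $\Phi(G)$ is the cohomology of the normal Morse data at $y$. It is also the stalk at $y$ of the perverse vanishing cycles of $G$ along $\ell$, which are supported at $y$, so (c) follows from \cite[Corollary 10.3.13]{KS} as well. If $G$ is supported at $y$, then $\Phi(G)=G_y$. (When $Y$ is a point, we take $B=Y$ and $\ell=0$.)

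\subsection{The Morse group of a direct image}
Rescale $\ell$ so that $\varepsilon=9$. Put $M=f^{-1}(B)$ and $\varphi=\re\ell\circ f$, and define $V$ and $\check V$ as in \S\ref{sec:wit}.

\begin{proposition}\label{prop:morse}
There are isomorphisms $V^j\simeq H^j\Phi(K)=\Phi(P^j)$, compatible with cup product by classes on $U$ and with the natural maps from $H_Z^{n+j}(U,\cF)$. The spaces $V$ and $\check V$ are finite-dimensional and their pairing is perfect.
\end{proposition}

\begin{proof}
By (a), (b) and \eqref{eq:subm}, $\overline M=f^{-1}(\overline B)$ is a compact manifold with boundary $\partial M=f^{-1}(\partial B)$, the critical points of $\varphi$ lie in $Z\subset\{\varphi=0\}$, and $\varphi_{|\partial M}$ has no critical value in $[-9,9]$. By Ehresmann's theorem, $\varphi_{|\partial M}$ is a trivial fibration over $[-9,9]$, and $\varphi$ is a trivial fibration of the pair $(\overline M,\partial M)$ over $[-9,-1]$ and over $[1,9]$.

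A local system on the product of a manifold with a half-open interval has no compactly supported cohomology. So we may add or remove such products, and the natural maps give isomorphisms
\begin{gather*}
H^{n+j}_c(\overline M\cap\{-9<\varphi\leq9\},\cF)\simeq V^j\simeq H^{n+j}_c(M\cap\{-1<\varphi\leq1\},\cF),\\
\check V^{-j}\simeq H^{n-j}_c(\overline M\cap\{-1\leq\varphi<1\},\cF^\vee).
\end{gather*}
The first group is $H^j\Phi(K)$ by proper base change, and this equals $\Phi(P^j)$ by (c). The two groups on the right are the cohomology groups of the compact manifold with corners $\overline M\cap\{|\varphi|\leq1\}$ relative to complementary parts of its boundary. They are finite-dimensional, and our pairing is their Poincar\'e--Lefschetz duality.
\end{proof}

\section{The decomposition theorem}\label{sec:dec}

A semisimple local system on $X$ is harmonic, and an ample class is a K\"ahler class. So parts (1)--(3) of the Main Theorem are a special case of the following.

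\begin{theorem}\label{th:kahler}
Let $(U,\omega)$ be a K\"ahler manifold of dimension $n$, $\cF$ a harmonic local system on $U$, and $f:U\to Y$ a proper holomorphic map to a complex manifold. Then assertions \textup{(1)--(3)} of the Main Theorem hold for $K=Rf_*\cF[n]$ and $\eta=[\omega]$.
\end{theorem}

Fix an adapted stratification $\cS$. The hypotheses pass to normal slices. At a point stratum $y$, with the notation of \S\ref{sec:morse}, the function $\varphi$ is pluriharmonic and
\[
\omega-f^*\bigl(i\partial\bar\partial\log(r^2-|z|^2)\bigr)
\]
is a K\"ahler form on $M$ in the class $\eta$. It is complete, because $f$ is proper and $-i\partial\bar\partial\log(r^2-|z|^2)$ is complete on $B$. By Proposition \ref{prop:morse}, Theorem \ref{th:wit} therefore applies to $V=\bigoplus_j\Phi(P^j)$.

\subsection{Proof of (1) and (2)}
Suppose that the kernel or the cokernel $N$ of $\eta^k:P^{-k}\to P^k$ is nonzero. Take a normal slice at a point $y$ of a stratum of maximal dimension in the support of $N$. By \S\ref{subsec:strat}, we are reduced to the case where $\{y\}$ is a stratum and $N\neq0$ is supported at $y$. Then $\Phi(N)=N_y\neq0$. But $\Phi$ is exact, and $\Phi(\eta^k)$ is bijective by Theorem \ref{th:wit}(1). This contradiction proves (1).

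In a triangulated category with a $t$-structure, a bounded object $K$ with a morphism $\eta:K\to K[2]$ satisfying (1) is the direct sum of its shifted cohomology objects \cite{Del68,Del94}. This proves (2). We fix a decomposition that induces the identity on each $P^j$.

\subsection{Proof of (3)}

\begin{lemma}\label{lem:split}
For every $j$ and every stratum $S$ of dimension $d$, the natural morphism $\cH^{-d}(i_S^!P^j)\to\cH^{-d}(i_S^*P^j)$ is an isomorphism.
\end{lemma}

\begin{proof}
By passing to a normal slice we may assume $S=\{y\}$. Write $i=i_S$. By Verdier duality, the transpose of our map is the same map for $\cF^\vee$ and $-j$. It is thus enough to prove injectivity.

Let $A\subset V$ and $\check A\subset\check V$ be the images of $H^*_Z(U,\cF)$ and $H^*_Z(U,\cF^\vee)$. They are stable under $\eta$. By (2), the map $H^{n+j}_Z(U,\cF)=H^j(i^!K)\to H^j\Phi(K)=V^j$ is the direct sum over $l$ of the maps
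\[
H^{j-l}(i^!P^l)\longrightarrow H^{j-l}\Phi(P^l).
\]
The target is zero unless $l=j$. For $l=j$, the map is obtained by applying the exact functor $\Phi$ to the inclusion of $i_*H^0(i^!P^j)$, the largest subobject of $P^j$ supported at $y$. Hence $H^0(i^!P^j)$ maps isomorphically onto $A^j$. It now follows from (1) that $\eta^k:A^{-k}\to A^k$ is bijective.

Let $0\neq a\in A^{-k}$ with $\eta^{k+1}a=0$. By Proposition \ref{prop:cur}, $a=[T]$ for a current $T$ supported on $Z$ with $DT=D^cT=0$ and $\varphi T=0$. Then $[\sigma T]$ belongs to $\check A$, and it is not orthogonal to $\eta^ka$ by Theorem \ref{th:wit}(2). By Lemma \ref{lem:orth}, no nonzero element of $A$ is orthogonal to $\check A$.

Thus every nonzero $\alpha\in H^0(i^!P^j)\subset H_Z^{n+j}(U,\cF)$ pairs nontrivially with some class in $H_Z^{n-j}(U,\cF^\vee)$. This pairing depends only on the image of $\alpha$ in $H^{n+j}(Z,\cF)=H^j(i^*K)$. So that image is nonzero, and it is the image of $\alpha$ in the summand $H^0(i^*P^j)$.
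\end{proof}

The rest is formal (compare \cite[Lemma 4.1.3]{dCM}). Let $Y_d$ be the open union of the strata of dimension at least $d$, let $i$ be the inclusion of $Y_d\setminus Y_{d+1}$ in $Y_d$, and put $P=P^j_{|Y_d}$. The largest subobject and the largest quotient of $P$ supported on $Y_d\setminus Y_{d+1}$ are $i_*\cH^{-d}(i^!P)[d]$ and $i_*\cH^{-d}(i^*P)[d]$. By Lemma \ref{lem:split} the first maps isomorphically to the second, so it is a direct summand of $P$. A complement has no subobject or quotient supported on $Y_d\setminus Y_{d+1}$, and is therefore the intermediate extension of $P^j_{|Y_{d+1}}$. Descending induction on $d$ gives
\begin{equation}\label{eq:IC}
P^j=\bigoplus_{S\in\cS}\IC(\cL^j_S),\qquad\cL^j_S=\cH^{-\dim S}(P^j)_{|S}.
\end{equation}
This ends the proof of Theorem \ref{th:kahler}.\qed

\section{Semisimplicity}\label{sec:ss}

\subsection{Monodromy over projective space}
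Let $\cF$ be a harmonic local system on a projective manifold $X$, and let $p:X\to\PP^d$ be a morphism that is smooth over a dense Zariski open set $\Omega$. The group $\Gamma=\pi_1(\Omega,b)$ acts on $E=H^*(X_b,\cF)$ and on its Poincar\'e dual $\check E=H^*(X_b,\cF^\vee)$. We are free to shrink $\Omega$, since this does not change the monodromy group.

\begin{lemma}\label{lem:inv}
For every nonzero $\Gamma$-invariant vector of $E$, there is a $\Gamma$-invariant linear form on $E$ that does not vanish on it.
\end{lemma}

\begin{proof}
Fix a K\"ahler form on $X$, with class $\eta$. We apply Lemma \ref{lem:orth} to $A=E^\Gamma$ and $\check A=\check E^\Gamma$, with degrees shifted by $\dim X_b$. Condition (1) follows from the Hard Lefschetz Theorem on $X_b$, because $\eta$ commutes with $\Gamma$.

Put $\cL=(R^mp_*\cF)_{|\Omega}$. By Theorem \ref{th:kahler}, $\IC(\cL)[-d-m]$ is a direct summand of $Rp_*\cF$. Since $H^{-d}(\PP^d,\IC(\cL))=H^0(\Omega,\cL)$, every invariant class in $H^m(X_b,\cF)$ is the restriction of a class on $X$.

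Let $0\neq a\in A^{-k}$ with $\eta^{k+1}a=0$, and choose a harmonic form $u$ on $X$ whose restriction $u_b$ to $X_b$ represents $a$. The form $\sigma u$ is harmonic too, so its restriction $\sigma u_b$ represents a class $\check a\in\check A$. Let $x$ be the harmonic part of $u_b$. Then $\sigma x$ is the harmonic part of $\sigma u_b$, and $L^{k+1}x=0$. By Lemma \ref{lem:pointwise}, $\langle\eta^ka,\check a\rangle=\int_{X_b}L^kx\wedge\sigma x\neq0$. This is condition (2).
\end{proof}

\begin{proposition}\label{prop:ss}
The representation $E$ of $\Gamma$ is semisimple.
\end{proposition}

\begin{proof}
Let $W\subset E$ be a subrepresentation of dimension $r\geq1$. We first show that the character $\bigwedge^rW$ has finite order. The group $H_1(\Omega,\mathbb Z)$ is generated by finitely many small loops, one around each divisorial component of $\PP^d\setminus\Omega$. So it suffices to see that the eigenvalues of such a loop on $E$ are roots of unity. Take the loop in a general line, whose inverse image in $X$ is smooth by Bertini's theorem. After blowing up the special fibre, the map to the line is locally a monomial. As $\cF$ is locally constant across the special fibre, the monodromy acts with finite order on the cohomology sheaves of the nearby cycles of $\cF$. By the hypercohomology spectral sequence, it is quasi-unipotent on $E$.

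Let $w$ span $\bigwedge^rW$, and choose $N\geq1$ such that the vector
\[
w^{\otimes N}\in\bigl(\textstyle\bigwedge^rE\bigr)^{\otimes N}\subset E^{\otimes rN}
\]
is invariant. Take the closure in $X^{rN}$ of the $rN$-fold fibre power of $p^{-1}(\Omega)$ over $\Omega$, and resolve its singularities without changing it over $\Omega$. The tensor product of the $rN$ pull-backs of $\cF$ is harmonic on this manifold, and the cohomology of the fibre over $b$ is $E^{\otimes rN}$. By Lemma \ref{lem:inv}, there is an invariant linear form $\mu$ with $\mu(w^{\otimes N})\neq0$.

The linear form $\rho(\xi)=\mu(\xi\otimes w^{\otimes(N-1)})$ on $\bigwedge^rE$ has a $\Gamma$-stable kernel, and $\rho(w)\neq0$. Therefore
\[
W'=\bigl\{e\in E\ :\ \rho(e\wedge\xi)=0\text{ for all }\xi\in\textstyle\bigwedge^{r-1}W\bigr\}
\]
is $\Gamma$-stable, has codimension at most $r$, and meets $W$ only in $0$. It is a complement to $W$.
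\end{proof}

\subsection{End of the proof of the Main Theorem}
Assume that $U=X$ and that $Y$ is projective. Then $f$ and the strata are algebraic, by Chow's theorem. We may assume that $X$ is connected and that $Y=\PP^N$. Let $\cL=\cL^j_S\neq0$ be as in \eqref{eq:IC}, with $d=\dim S\geq1$.

Blow up $Y$ along a linear subspace of dimension $N-d-1$ disjoint from $\overline S$, and resolve the indeterminacy of the resulting rational map from $X$. The pull-back of $\cF$ is harmonic. Nothing changes over a neighbourhood of $\overline S$, so by \eqref{eq:IC} the complex $\IC(\cL)[-j]$ is still a summand of the new direct image. We may thus assume that there is a morphism $q:Y\to\PP^d$ that is finite and surjective on $\overline S$.

Put $p=q\circ f$. Then $Rq_*\IC(\cL)[-j]$ is a direct summand of $Rp_*\cF[n]$. Over a small dense Zariski open set $\Omega\subset\PP^d$, the map $\overline S\to\PP^d$ restricts to a finite covering $q:S^\circ\to\Omega$ with $S^\circ\subset S$. So $q_*(\cL_{|S^\circ})$ is a direct summand of $(R^{n+j-d}p_*\cF)_{|\Omega}$, and it is semisimple by Proposition \ref{prop:ss}. Restriction to a subgroup of finite index preserves semisimplicity. Hence $q^*q_*(\cL_{|S^\circ})$ is semisimple, and so is its quotient $\cL_{|S^\circ}$. As $\pi_1(S^\circ)\to\pi_1(S)$ is onto, $\cL$ is semisimple. This proves (4).\qed

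\end{document}
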